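\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[Lower bounds for the Riesz transform]{Lower bounds for the Riesz transform of a nonnegative function on its own support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vector Riesz transform of a nonnegative function satisfies
$\int f|Rf|^{q-1}\asymp\int f^q$ for every $q>2$, with constants independent of the dimension,
and that this range of exponents is optimal. In particular,
$\int_E|R\chi_E|^2\geq c|E|$ for every set $E\subset\R^N$ of finite measure, with an absolute constant $c>0$.
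\end{abstract}
\maketitle

\section{Introduction}

This paper deals with lower bounds for the vector Riesz transform
\begin{equation*}
Rf(x)=c_N\,\mathrm{p.v.}\int_{\R^N}\frac{x-z}{|x-z|^{N+1}}f(z)\,dz,
\qquad c_N=\frac{\Gamma\left(\frac{N+1}{2}\right)}{\pi^{\frac{N+1}{2}}},\qquad N\geq1,
\end{equation*}
on the set where $f$ does not vanish. The model problem is to decide whether there is a constant $c>0$ such that
\begin{equation}\label{problem}
\int_E|R\chi_E|^2dx\geq c\,|E|\qquad\text{for every measurable set $E\subset\R^N$ with $|E|<\infty$.}
\tag{$P$}
\end{equation}
Since $\int_{\R^N}|R\chi_E|^2dx=|E|$, the issue is whether nearly all of this integral can come from the complement of $E$.
For $N=1$ it cannot. In that case $R$ is the Hilbert transform $H$, and Cauchy's theorem applied to $(f+iHf)^3$ gives
\begin{equation}\label{onedim}
\int_{\R}f\,(Hf)^2dx=\frac13\int_{\R}f^3dx .
\end{equation}
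For $N\geq2$ there is no such identity, and the symmetrization of the kernel that leads to Menger curvature loses its sign (see \cite{F}).
To the best of our knowledge, the question \eqref{problem} goes back to Mateu and Tolsa \cite{MT} and to Tolsa and Verdera \cite{TV},
and it has remained open for every $N\geq2$, even with $c$ depending on $N$.

Our main result is a substitute for \eqref{onedim} in all dimensions and for a full range of exponents.

\begin{theorem}\label{th:main}
For every $2<q<\infty$ there exists a constant $C_q$, depending only on $q$, with the following property.
If $N\geq1$ and $0\leq f\in L^p(\R^N)$ for some $2\leq p<\infty$, then
\begin{equation}\label{main}
\frac{1}{C_q}\int_{\R^N}f^qdx\leq\int_{\R^N}f\,|Rf|^{q-1}dx\leq C_q\int_{\R^N}f^qdx .
\end{equation}
In particular, $f\in L^q(\R^N)$ as soon as the middle integral is finite.
\end{theorem}

The choice $q=3$, $f=\chi_E$ proves \eqref{problem} with an absolute constant.
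Neither $q>2$ nor $p\geq 2$ can be relaxed, in any dimension (Theorem \ref{th:sharp}).
Behind Theorem \ref{th:main} lies an estimate for level sets, which also covers the two endpoints $q=2$ and $q=\infty$.

\begin{theorem}\label{th:level}
Let $0\leq f\in L^p(\R^N)$ for some $2\leq p<\infty$. Then, for all $0\leq k<h$,
\begin{equation}\label{level}
(h-k)^2\,\big|\{x\in\R^N:|Rf(x)|>h\}\big|\leq C(N)\int_{\R^N}f\,\big(|Rf|-k\big)_+\,dx .
\end{equation}
In particular,
\begin{equation}\label{endpoints}
\|Rf\|_{L^{2,\infty}(\R^N)}^2\leq C(N)\int_{\R^N}f\,|Rf|\,dx
\qquad\text{and}\qquad
\|Rf\|_{L^\infty(\R^N)}=\|Rf\|_{L^\infty(\{f>0\})}.
\end{equation}
\end{theorem}

The proofs rely on an idea of Eiderman, Nazarov and Volberg \cite{ENV}: one minimizes a penalized energy over modifications of a given measure,
and then spreads the resulting Euler--Lagrange inequality to the whole space by a maximum principle.
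This idea was developed in \cite{JNV,JNRT} for the kernels $x/|x|^{s+1}$ with $N-1<s<N$, and in \cite{DT} for measures of codimension one.
The lower bounds obtained there do not give \eqref{problem}. Those of \cite{JNV,JNRT} exclude $s=N$.
The one of \cite{DT} is expressed through the Jones $\beta$-numbers, which vanish for a measure carried by a hyperplane,
and it contains an additive error proportional to the total mass.

We modify the method in two ways. First, we add one variable and spread $f$ over a thin layer of $\R^{N+1}$.
There the singular integral becomes a continuous Newtonian field, and the classical maximum principle applies to the minimizer although the latter is merely bounded.
Second, we use a truncated energy, in the manner of De Giorgi and Stampacchia (see \cite{S}), and we minimize with respect to the truncation level as well.
The outcome is a decomposition of $f$ whose errors are \emph{linear} in the truncated energy, so that they can be integrated over all levels.
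No stopping time construction is needed. As a by-product we obtain a strong type inequality for Lipschitz harmonic capacity (Theorem \ref{th:capacity}).

In the final section we apply Theorem \ref{th:main} to harmonic functions in the half-space $\R^{N+1}_+=\R^N\times(0,\infty)$ with mixed boundary data.
Given a measurable set $\Sigma\subset\R^N$, consider
\begin{equation}\label{mixed}
\left\{
\begin{array}{rl}
\Delta U=0 & \text{in }\R^{N+1}_+,\\
-\partial_yU\geq0 & \text{a.e. on }\Sigma\times\{0\},\\
\partial_yU=0 & \text{a.e. on }(\R^N\setminus\Sigma)\times\{0\},
\end{array}
\right.
\qquad\quad \sup_{y>0}\|\nabla U(\cdot,y)\|_{L^2(\R^N)}<\infty .
\tag{$P_\Sigma$}
\end{equation}
These are the sign conditions of the Signorini problem with contact set $\Sigma$. No regularity of $\Sigma$ is assumed.

\begin{theorem}\label{th:mixed}
For every $2<q<\infty$ there exists $C_q'$, depending only on $q$, such that every solution to \eqref{mixed} satisfies
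\begin{equation}\label{rellich}
\|\nabla U(\cdot,0)\|_{L^q(\R^N)}\leq C_q'\,\|\nabla_xU(\cdot,0)\|_{L^q(\Sigma)}.
\end{equation}
\end{theorem}

Here too the exponent $q=2$ has to be excluded.
The sign of $f$ is used in an essential way, and we make no claim for functions that change sign. Nor do we determine the best constant in \eqref{problem}.

\section{Functional setting and preliminary results}

All functions are real valued or take values in a Euclidean space, and $\|\cdot\|_q$ is the norm of $L^q(\R^N)$.
We write $R=(R_1,\ldots,R_N)$, and $R^*\zeta=-\sum_jR_j\zeta_j$ for the adjoint, which acts on vector fields.
We shall use the following classical facts (see \cite[Chapters II and III]{St}). One has $R^*R=\mathrm{Id}$,
\begin{equation}\label{L2}
\|Rg\|_2=\|g\|_2,\qquad\|R^*\zeta\|_2\leq\|\zeta\|_2,
\end{equation}
and, for $\lambda>0$,
\begin{equation}\label{weak}
|\{|Rg|>\lambda\}|\leq\frac{C(N)}{\lambda}\|g\|_1,\qquad
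|\{|R^*\zeta|>\lambda\}|\leq\frac{C(N)}{\lambda}\|\zeta\|_1 .
\end{equation}
We also need Stein's dimension-free $L^q$ bound, in the explicit form due to Ba\~nuelos and Wang \cite{BW}:
\begin{equation*}
\|Rg\|_q\leq2\big(\max\{q,q'\}-1\big)\|g\|_q,\qquad 1<q<\infty,\quad q'=\frac{q}{q-1}.
\end{equation*}
Let $g\in L^p(\R^N)$ for some $1<p<\infty$. Since $\int g\psi=\int Rg\cdot R\psi$ for every $\psi\in C_c^\infty(\R^N)$, duality gives
\begin{equation}\label{Lq}
\frac{1}{2q-2}\|g\|_q\leq\|Rg\|_q\leq(2q-2)\|g\|_q,\qquad 2\leq q<\infty,
\end{equation}
where the norms are allowed to be infinite.

Next we pass to $\R^{N+1}$, whose points are denoted by $X=(x,y)$. Let $L_c^\infty(\R^{N+1})$ be the space of bounded measurable functions with compact support.
For a function $g$ and a vector field $\eta$ in this space we set
\begin{equation*}
\cR g(X)=\int K(X-Y)\,g(Y)\,dY,\qquad
\cR^*\eta(X)=\int K(Y-X)\cdot\eta(Y)\,dY,\qquad
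K(X)=c_N\frac{X}{|X|^{N+1}}.
\end{equation*}
The kernel $K$ is locally integrable in $\R^{N+1}$, and it is a multiple of the gradient of the fundamental solution of the Laplacian. Therefore:
\begin{itemize}
\item[(i)] $\cR g$ and $\cR^*\eta$ are continuous and tend to $0$ at infinity;
\item[(ii)] $\cR g$ is harmonic in every open set where $g=0$ a.e., and likewise for $\cR^*\eta$;
\item[(iii)] $\int\eta\cdot\cR g\,dX=\int g\,\cR^*\eta\,dX$.
\end{itemize}

To return to $\R^N$ we use the Poisson kernel $P_\tau(x)=c_N\tau(|x|^2+\tau^2)^{-\frac{N+1}{2}}$. For $y\in\R$, define
\begin{equation*}
S_yg=\int_{\R}P_{|y-z|}*g(\cdot,z)\,dz\ \in L^1(\R^N)\cap L^2(\R^N).
\end{equation*}
The operator $S_y$ preserves positivity and total integrals. It acts on vector fields componentwise, and $|S_y\eta|\leq S_y|\eta|$.
We identify $\R^N$ with $\R^N\times\{0\}$.

\begin{lemma}\label{lem:trace}
Let $\Pi$ be the orthogonal projection of $\R^{N+1}$ onto a linear subspace $V\subset\R^N$.
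Let $g$ and $\eta$ belong to $L_c^\infty(\R^{N+1})$, with $\eta$ taking values in $V$. Then, for every $y\in\R$,
\begin{equation*}
\Pi\cR g(\cdot,y)=\Pi R(S_yg)\qquad\text{and}\qquad\cR^*\eta(\cdot,y)=R^*(S_y\eta)\qquad\text{a.e. in }\R^N.
\end{equation*}
\end{lemma}

\begin{proof}
For $1\leq j\leq N$ and $\tau\neq0$, the function $K_j(\cdot,\tau)$ is the $j$-th conjugate Poisson kernel at height $|\tau|$.
Hence $K_j(\cdot,\tau)*\psi=R_j(P_{|\tau|}*\psi)$ for every $\psi\in L^2(\R^N)$.
By Fubini's theorem and the continuity of $R_j$ on $L^2(\R^N)$,
\begin{equation*}
(K_j*g)(\cdot,y)=\int_\R R_j\big(P_{|y-z|}*g(\cdot,z)\big)\,dz=R_j(S_yg).
\end{equation*}
This is the first identity. The second one follows because $\cR^*\eta=-\sum_{j=1}^NK_j*\eta_j$.
\end{proof}

\section{Lower bounds}

This section contains the proofs of Theorems \ref{th:main} and \ref{th:level}.
We work first with bounded densities in $\R^{N+1}$, and then transfer the result to $\R^N$.

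\medskip
\noindent{\bf Notation.}
Given $\lambda>0$, $t\geq0$ and an orthogonal projection $\Pi$ of $\R^{N+1}$, we put
\begin{itemize}
\item[--] $\varphi(s)=\sqrt{\lambda^2+s_+^2}-\lambda$ for $s\in\R$,
\item[--] $G_t(v)=\varphi(|\Pi v|-t)$ for $v\in\R^{N+1}$.
\end{itemize}
The function $\varphi$ is convex and of class $C^1$, it vanishes on $(-\infty,0]$, and
\begin{equation}\label{phi}
0\leq\varphi'\leq1,\qquad s-\lambda\leq\varphi(s)\leq s_+ .
\end{equation}
Consequently $G_t$ is nonnegative, convex and of class $C^1$, and $G_t(0)=0$.
Its gradient lies in the range of $\Pi$ and satisfies
\begin{equation}\label{gradG}
|\nabla G_t(v)|=\varphi'(|\Pi v|-t)=-\partial_tG_t(v).
\end{equation}

\medskip
The next lemma is the core of the paper. Steps 3 and 4 of its proof follow the scheme of \cite{ENV}.

\begin{lemma}\label{lem:variational}
Let $0\leq\mu\in L_c^\infty(\R^{N+1})$, let $\Pi$ be an orthogonal projection of $\R^{N+1}$, and let $k\geq0$, $\lambda>0$ and $\cE>0$. Assume that
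\begin{equation*}
\int\big(|\Pi\cR\mu|-k\big)_+\,\mu\,dX\leq\cE .
\end{equation*}
Then there exist a function $\nu$ and a vector field $\eta$, with values in the range of $\Pi$, such that
\begin{equation}\label{var1}
|\eta|\leq\nu\leq\mu,\qquad\int(\mu-\nu)\,dX\leq\frac{\cE}{\lambda},\qquad\int|\eta|\,dX\leq\frac{\cE}{\lambda},
\end{equation}
and
\begin{equation}\label{var2}
|\Pi\cR\nu|+\cR^*\eta\leq k+3\lambda\qquad\text{at every point of }\R^{N+1}.
\end{equation}
\end{lemma}

\begin{proof}
For measurable $0\leq\nu\leq\mu$ and for $t\geq k$, consider
\begin{equation*}
J(\nu,t)=\int G_t(\cR\nu)\,\nu\,dX+\lambda\int(\mu-\nu)\,dX+\frac{\cE}{\lambda}(t-k).
\end{equation*}
The three terms are nonnegative, and $J(\mu,k)\leq\cE$ by \eqref{phi}.

\smallskip
\emph{Step 1: existence of a minimizer.}
Let $(\nu_j,t_j)$ be a minimizing sequence. The third term keeps $t_j$ bounded.
Along a subsequence, $t_j\to t\geq k$ and $\nu_j\to\nu$ weakly$^*$ in $L^\infty$, with $0\leq\nu\leq\mu$.
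For each $X$ the function $K(X-\cdot)$ is integrable on $\operatorname{supp}\mu$, so $\cR\nu_j\to\cR\nu$ pointwise, and this sequence is uniformly bounded.
Thus $G_{t_j}(\cR\nu_j)\to G_t(\cR\nu)$ in $L^1(\operatorname{supp}\mu)$, and $J(\nu_j,t_j)\to J(\nu,t)$.
Hence $(\nu,t)$ is a minimizer. From $J(\nu,t)\leq\cE$ we get
\begin{equation}\label{apriori}
\int(\mu-\nu)\,dX\leq\frac{\cE}{\lambda}\qquad\text{and}\qquad t\leq k+\lambda .
\end{equation}

\smallskip
\emph{Step 2: variation of the level.}
Define $\eta=\nu\,\nabla G_t(\cR\nu)$. This field takes values in the range of $\Pi$, and $|\eta|\leq\nu$.
Increasing $t$ is an admissible variation. Therefore, by \eqref{gradG},
\begin{equation*}
0\leq\frac{d}{d\tau}\Big|_{\tau=0^+}J(\nu,t+\tau)=-\int|\eta|\,dX+\frac{\cE}{\lambda}.
\end{equation*}
Together with \eqref{apriori}, this proves \eqref{var1}.

\smallskip
\emph{Step 3: variation of the density.}
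Set
\begin{equation*}
W=G_t(\cR\nu)+\cR^*\eta,\qquad A=\{X\in\R^{N+1}:W(X)>\lambda\}.
\end{equation*}
By (i), $W$ is continuous and tends to $G_t(0)=0$ at infinity, so $A$ is open and bounded.
The densities $\nu_\tau=(1-\tau\chi_A)\nu$, $0\leq\tau\leq1$, are admissible.
We may differentiate under the integral sign, because $G_t\in C^1$ and all the functions involved are bounded. Using (iii), we find
\begin{align*}
0\leq\frac{d}{d\tau}\Big|_{\tau=0^+}J(\nu_\tau,t)
&=-\int_AG_t(\cR\nu)\,\nu\,dX-\int\eta\cdot\cR(\chi_A\nu)\,dX+\lambda\int_A\nu\,dX\\
&=\int_A(\lambda-W)\,\nu\,dX .
\end{align*}
Since $\lambda-W<0$ in $A$ and $\nu\geq0$, it follows that $\nu=0$ a.e. in $A$. Then also $\eta=0$ a.e. in $A$.

\smallskip
\emph{Step 4: the maximum principle.}
Suppose that $A\neq\emptyset$. By Step 3 and (ii), both $\cR\nu$ and $\cR^*\eta$ are harmonic in $A$.
Since $G_t$ is convex, $W$ is subharmonic in $A$. But $W$ is continuous on $\overline A$ and equals $\lambda$ on $\partial A$.
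So $W\leq\lambda$ in $A$, which contradicts the definition of $A$. We conclude that $W\leq\lambda$ everywhere. Finally, \eqref{phi} and \eqref{apriori} give
\begin{equation*}
|\Pi\cR\nu|+\cR^*\eta\leq t+\lambda+W\leq k+3\lambda.\qedhere
\end{equation*}
\end{proof}

Before going back to $\R^N$, we record what Lemma \ref{lem:variational} says in $\R^{N+1}$ itself. This will not be used later.
The Lipschitz harmonic capacity of a compact set $F\subset\R^{N+1}$ is $\kappa(F)=\sup|\langle\Delta u,1\rangle|$,
where $u$ runs over the $1$-Lipschitz functions on $\R^{N+1}$ that are harmonic outside $F$.

\begin{theorem}\label{th:capacity}
Let $0\leq\mu\in L_c^\infty(\R^{N+1})$. Then, for all $0\leq k<h$,
\begin{equation}\label{cap}
(h-k)^2\,\kappa\big(\{|\cR\mu|\geq h\}\big)\leq C(N)\int\big(|\cR\mu|-k\big)_+\,\mu\,dX .
\end{equation}
Consequently, for every $2<q<\infty$,
\begin{equation*}
\int_0^\infty\kappa\big(\{|\cR\mu|\geq h\}\big)\,h^{q-1}dh\leq C(N,q)\int|\cR\mu|^{q-1}\mu\,dX .
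\end{equation*}
\end{theorem}

\begin{proof}
The set $F=\{|\cR\mu|\geq h\}$ is compact. By the theorems of Tolsa \cite{T} for $N=1$ and Volberg \cite{V} for $N\geq2$, we have $\kappa(F)\leq C(N)\sup\sigma(F)$.
Here $\sigma$ runs over the positive measures on $F$ such that $\sigma(B_r(X))\leq r^N$ for all balls,
and such that the truncated singular integrals with kernel $K/c_N$ have norm at most $1$ on $L^2(\sigma)$.
For such $\sigma$, the weak type theorem of Nazarov, Treil and Volberg \cite{NTV} says that these truncated operators map finite measures
into $L^{1,\infty}(\sigma)$ with norm at most $C(N)$. Letting the truncation tend to zero, we get
\begin{equation*}
\sigma(\{|\cR g|>\lambda\})\leq\frac{C(N)}{\lambda}\int|g|\,dX,\qquad g\in L_c^\infty(\R^{N+1}).
\end{equation*}
The same holds for $\cR^*$, by working with components.

Apply Lemma \ref{lem:variational} with $\Pi=\mathrm{Id}$, $\lambda=(h-k)/6$, and any $\cE$ larger than the integral in \eqref{cap}.
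By \eqref{var2}, $|\cR(\mu-\nu)|+|\cR^*\eta|\geq3\lambda$ on $F$.
Hence $\sigma(F)\leq C(N)\cE/\lambda^2$ by \eqref{var1}, and \eqref{cap} follows.
For the last assertion take $h=2k$, multiply by $k^{q-3}$ and integrate over $k>0$.
\end{proof}

Applying Lemma \ref{lem:variational} to thinner and thinner layers, we obtain the following decomposition in $\R^N$.

\begin{theorem}\label{th:decomposition}
Let $0\leq f\in L^2(\R^N)$, let $\Pi$ be the orthogonal projection onto a subspace $V\subset\R^N$, and let $k\geq0$ and $\lambda>0$. Put
\begin{equation*}
\cE=\int_{\R^N}f\,\big(|\Pi Rf|-k\big)_+dx .
\end{equation*}
Then there exist a function $b\geq0$ and a $V$-valued field $\zeta$ such that
\begin{equation}\label{dec1}
b+|\zeta|\leq f\ \text{ a.e.},\qquad\|b\|_1\leq\frac{\cE}{\lambda},\qquad\|\zeta\|_1\leq\frac{\cE}{\lambda},
\end{equation}
and
\begin{equation}\label{dec2}
|\Pi R(f-b)|+R^*\zeta\leq k+3\lambda\qquad\text{a.e. in }\R^N.
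\end{equation}
In particular,
\begin{equation}\label{dec3}
\big(|\Pi Rf|-k-3\lambda\big)_+\leq|Rb|+|R^*\zeta|\qquad\text{a.e. in }\R^N.
\end{equation}
\end{theorem}

\begin{proof}
Note that $\cE\leq\|f\|_2^2<\infty$. For $j\geq1$ let
\begin{equation*}
f_j=\min\{f,j\}\,\chi_{\{|x|<j\}},\qquad\rho_j=\frac j2\,\chi_{(-1/j,\,1/j)},\qquad\mu_j(x,y)=f_j(x)\rho_j(y).
\end{equation*}
We have $f_j\to f$ in $L^2(\R^N)$, and the Poisson semigroup is contractive and strongly continuous on this space. Hence
\begin{equation*}
\omega_j:=\sup_{0<\tau\leq2/j}\|P_\tau*f_j-f\|_2\longrightarrow0 .
\end{equation*}
For $|y|\leq1/j$, Minkowski's inequality gives $\|S_y\mu_j-f\|_2\leq\omega_j$. By Lemma \ref{lem:trace} and \eqref{L2},
\begin{equation*}
\|\Pi\cR\mu_j(\cdot,y)-\Pi Rf\|_2\leq\omega_j\qquad\text{for }|y|\leq1/j .
\end{equation*}
Since $f_j\leq f$ and $\int\rho_j=1$, we deduce that
\begin{equation*}
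\int\big(|\Pi\cR\mu_j|-k\big)_+\mu_j\,dX\leq\cE+\omega_j\|f\|_2+\frac1j=:\cE_j .
\end{equation*}

Let $\nu_j$ and $\eta_j$ be given by Lemma \ref{lem:variational} for $\mu_j$ and $\cE_j$, and set
\begin{equation*}
F_j=S_0\mu_j,\qquad b_j=S_0(\mu_j-\nu_j),\qquad\zeta_j=S_0\eta_j .
\end{equation*}
By \eqref{var1} and the properties of $S_0$,
\begin{equation}\label{approx1}
b_j\geq0,\qquad b_j+|\zeta_j|\leq F_j,\qquad\lambda\|b_j\|_1\leq\cE_j,\qquad\lambda\|\zeta_j\|_1\leq\cE_j .
\end{equation}
Inequality \eqref{var2} holds at every point, in particular on $\{y=0\}$. By Lemma \ref{lem:trace} it reads there
\begin{equation}\label{approx2}
|\Pi R(F_j-b_j)|+R^*\zeta_j\leq k+3\lambda\qquad\text{a.e. in }\R^N.
\end{equation}

Now $F_j\to f$ in $L^2(\R^N)$ and $\cE_j\to\cE$. By \eqref{approx1}, $b_j$ and $\zeta_j$ are bounded in $L^2$,
so along a subsequence they converge weakly to some $b$ and $\zeta$.
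Regard \eqref{approx1}--\eqref{approx2} as conditions on the quadruple $(F_j,b_j,\zeta_j,\cE_j)$.
They define a convex subset of $L^2(\R^N)\times L^2(\R^N)\times L^2(\R^N;V)\times\R$.
This subset is strongly closed, by \eqref{L2}, passage to a.e. convergent subsequences and Fatou's lemma.
It is therefore weakly closed, and it contains $(f,b,\zeta,\cE)$. This proves \eqref{dec1} and \eqref{dec2}.
The triangle inequality gives \eqref{dec3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:level}]
Assume first that $p=2$. Apply Theorem \ref{th:decomposition} with $V=\R^N$ and $\lambda=(h-k)/5$.
By \eqref{dec3}, \eqref{weak} and \eqref{dec1},
\begin{equation}\label{split}
|\{|Rf|>h\}|\leq|\{|Rb|>\lambda\}|+|\{|R^*\zeta|>\lambda\}|\leq\frac{C(N)}{\lambda^2}\,\cE,
\end{equation}
which is \eqref{level}.

Let now $p>2$ and $k>0$. The functions $f_j=\min\{f,j\}\chi_{\{|x|<j\}}$ belong to $L^2(\R^N)$ and converge to $f$ in $L^p(\R^N)$.
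Along a subsequence, $Rf_j\to Rf$ a.e. and $|Rf_j|\leq\Phi$ for some $\Phi\in L^p(\R^N)$. Then
\begin{equation*}
f_j\big(|Rf_j|-k\big)_+\leq k^{2-p}f\,\Phi^{p-1}\in L^1(\R^N).
\end{equation*}
So we can pass to the limit in \eqref{level} for $f_j$, by dominated convergence on the right and by Fatou's lemma on the left.
The case $k=0$ follows on letting $k\downarrow0$.

The first assertion in \eqref{endpoints} is \eqref{level} with $k=0$.
For the second one we may assume that $k:=\|Rf\|_{L^\infty(\{f>0\})}$ is finite.
With this $k$ the right-hand side of \eqref{level} vanishes, so $|Rf|\leq h$ a.e. for every $h>k$.
\end{proof}

\begin{remark}
A single Riesz transform satisfies \eqref{level} with an absolute constant.
Indeed, take $V=\R e_1$ in Theorem \ref{th:decomposition}, so that $R^*\zeta=-R_1\zeta_1$.
In \eqref{split} use the bound $\lambda|\{|Rg|>\lambda\}|\leq2\|g\|_1$ of Ouyang, Spector and Stockdale \cite{OSS}. This gives
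\begin{equation*}
(h-k)^2\,|\{|R_1f|>h\}|\leq100\int_{\R^N}f\,\big(|R_1f|-k\big)_+dx .
\end{equation*}
\end{remark}

We can now prove the main theorem. To keep the constant independent of $N$, we use \eqref{level} only qualitatively,
and we estimate the errors in \eqref{dec3} in $L^2$.

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $I=\int f|Rf|^{q-1}dx$. H\"older's inequality and \eqref{Lq} give
\begin{equation*}
I\leq(2q-2)^{q-1}\|f\|_q^q .
\end{equation*}
For the opposite bound we may assume that $I<\infty$. Since $q>2$, for every $a\geq0$ we have
\begin{equation}\label{beta}
\int_0^\infty(a-\lambda)_+\lambda^{q-3}d\lambda=\frac{a^{q-1}}{(q-1)(q-2)},\qquad
\int_0^\infty(a-\lambda)_+^2\lambda^{q-3}d\lambda=\frac{2a^{q}}{q(q-1)(q-2)}.
\end{equation}

\smallskip
\emph{Step 1: $f\in L^q(\R^N)$.}
Use \eqref{level} with $k=\lambda$ and $h=2\lambda$, multiply by $\lambda^{q-3}$ and integrate. By \eqref{beta},
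\begin{equation*}
\int_0^\infty|\{|Rf|>2\lambda\}|\,\lambda^{q-1}d\lambda\leq\frac{C(N)}{(q-1)(q-2)}\,I<\infty .
\end{equation*}
Thus $Rf\in L^q(\R^N)$, and $f\in L^q(\R^N)$ by \eqref{Lq}.
All the terms in \eqref{main} are continuous on $L^q(\R^N)$. It is therefore enough to treat $0\leq f\in L^2(\R^N)\cap L^q(\R^N)$.

\smallskip
\emph{Step 2: an estimate at each level.}
Let $\lambda>0$ and $M>0$. Apply Theorem \ref{th:decomposition} with $V=\R^N$ and $k=\lambda$, and put $g=b+|\zeta|$.
Since $0\leq g\leq f$,
\begin{equation*}
b^2+|\zeta|^2\leq g^2\leq fg\leq M\lambda\,g+f\,(f-M\lambda)_+ .
\end{equation*}
Moreover $\lambda\|g\|_1\leq2\int f(|Rf|-\lambda)_+dx$ by \eqref{dec1}. From \eqref{dec3} and \eqref{L2} we obtain
\begin{equation}\label{L2level}
\begin{split}
\int_{\R^N}\big(|Rf|-4\lambda\big)_+^2dx&\leq2\int_{\R^N}\big(b^2+|\zeta|^2\big)dx\\
&\leq4M\int_{\R^N}f\,\big(|Rf|-\lambda\big)_+dx+2\int_{\R^N}f\,(f-M\lambda)_+dx .
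\end{split}
\end{equation}

\smallskip
\emph{Step 3: integration over the levels.}
Multiply \eqref{L2level} by $(q-1)(q-2)\lambda^{q-3}$ and integrate over $\lambda>0$. By \eqref{beta},
\begin{equation*}
\frac{2}{q}\,4^{2-q}\,\|Rf\|_q^q\leq4M\,I+2M^{2-q}\|f\|_q^q .
\end{equation*}
Set $D=q\,4^{q-2}(2q-2)^q$. Then \eqref{Lq} yields
\begin{equation*}
\|f\|_q^q\leq2DM\,I+DM^{2-q}\|f\|_q^q .
\end{equation*}
We choose $M=(2D)^{\frac{1}{q-2}}$, so that $DM^{2-q}=\frac12$. Since $\|f\|_q<\infty$, the last term can be absorbed, and $\|f\|_q^q\leq4DM\,I$.
Hence both inequalities in \eqref{main} hold with
\begin{equation}\label{constant}
C_q=2\left(2q\,4^{q-2}(2q-2)^q\right)^{\frac{q-1}{q-2}},
\end{equation}
and the proof is finished.
\end{proof}

For sets we get somewhat more than \eqref{problem}.

\begin{corollary}\label{cor:sets}
There is an absolute constant $c>0$ such that, for every $N\geq1$ and every measurable set $E\subset\R^N$ of finite measure,
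\begin{equation*}
\int_E|R\chi_E|^2dx\geq c\,|E|\qquad\text{and}\qquad\big|\{x\in E:|R\chi_E(x)|\geq c\}\big|\geq c\,|E| .
\end{equation*}
\end{corollary}

\begin{proof}
Theorem \ref{th:main} with $q=3$ gives the first inequality with the constant $a=1/C_3$.
Let $E'=\{x\in E:|R\chi_E(x)|^2\geq a/2\}$. By the Cauchy--Schwarz inequality and \eqref{Lq} with $q=4$,
\begin{equation*}
\frac a2\,|E|\leq\int_{E'}|R\chi_E|^2dx\leq36\,|E'|^{1/2}|E|^{1/2}.
\end{equation*}
Hence $|E'|\geq(a/72)^2|E|$, and we may take $c=(a/72)^2$.
\end{proof}

\section{Mixed boundary data and optimality of the exponents}

We turn to problem \eqref{mixed}. The integrability condition there implies that $\nabla U$ is the Poisson integral of its boundary values,
which belong to $L^2(\R^N)$. Put $f=-\partial_yU(\cdot,0)$. Taking the Fourier transform in $x$ of the identity
$\partial_y\nabla_xU=\nabla_x\partial_yU$, we find
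\begin{equation}\label{conjugate}
\nabla U(\cdot,0)=-(Rf,f).
\end{equation}
Conversely, every $0\leq f\in L^2(\R^N)$ that vanishes outside $\Sigma$ arises in this way from a solution to \eqref{mixed}.
In the following proof we cannot apply \eqref{main} with exponent $q$ at once, because $f$ is not yet known to lie in $L^q(\R^N)$.

\begin{proof}[Proof of Theorem \ref{th:mixed}]
Let $G=|Rf|\chi_\Sigma\in L^2(\R^N)$. We may assume that $G\in L^q(\R^N)$. Define
\begin{equation*}
p_0=2,\qquad p_{j+1}=1+\frac{q}{p_j'}=1+q-\frac{q}{p_j}.
\end{equation*}
We have $p_{j+1}-p_j=(p_j-1)(q-p_j)/p_j$ and $q-p_{j+1}=(q-p_j)/p_j$. So $p_j$ increases strictly to $q$.
Suppose that $f\in L^{p_j}(\R^N)$. Since $f$ vanishes outside $\Sigma$,
\begin{equation*}
\int_{\R^N}f\,|Rf|^{p_{j+1}-1}dx=\int_{\R^N}f\,G^{q/p_j'}dx\leq\|f\|_{p_j}\|G\|_q^{q/p_j'}<\infty,
\end{equation*}
and Theorem \ref{th:main} shows that $f\in L^{p_{j+1}}(\R^N)$. By induction, $f\in L^{p_j}(\R^N)$ for all $j$.

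For $p=p_j$ with $j\geq1$, Theorem \ref{th:main} and H\"older's inequality now give $\|f\|_p^p\leq C_p\|f\|_p\|G\|_p^{p-1}$, that is,
\begin{equation*}
\|f\|_p\leq C_p^{\frac{1}{p-1}}\|G\|_p .
\end{equation*}
The constant \eqref{constant} is a continuous function of the exponent, and $\|G\|_{p_j}\to\|G\|_q$ because $G\in L^2\cap L^q$.
By Fatou's lemma, $\|f\|_q\leq C_q^{1/(q-1)}\|G\|_q$. In view of \eqref{conjugate} and \eqref{Lq}, inequality \eqref{rellich} holds with
$C_q'=(2q-1)\,C_q^{1/(q-1)}$.
\end{proof}

It remains to show that the restrictions on the exponents are necessary.
The obstruction is the square root singularity that appears where a Dirichlet condition meets a Neumann condition.

\begin{theorem}\label{th:sharp}
Let $N\geq1$ and let $B$ be the unit ball of $\R^N$.
\begin{itemize}
\item[(a)] Theorems \ref{th:main} and \ref{th:level} are false for every $1<p<2$.
\item[(b)] For $1<q\leq2$ there is no constant $C$ such that $\int f^q\leq C\int f|Rf|^{q-1}$ for all bounded $f\geq0$ vanishing outside $B$.
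\item[(c)] For $q=2$ and $\Sigma=B$ there is no constant for which \eqref{rellich} holds.
\end{itemize}
\end{theorem}

\begin{proof}
Let $f_0(x)=(1-|x|^2)^{-1/2}\chi_B(x)$. Here the constants may depend on $N$ and on the exponents.
For $t\geq1$ the measure of $\{f_0>t\}$ is comparable to $t^{-2}$. In particular, $f_0\in L^p(\R^N)$ exactly when $p<2$. Moreover,
\begin{equation}\label{equilibrium}
Rf_0=0\qquad\text{a.e. in }B.
\end{equation}
For $N=1$ this is the classical formula for the Hilbert transform of the arcsine density.
For $N\geq2$, the potential $|x|^{1-N}*f_0$ is constant in $B$ by a formula of M.~Riesz (see \cite[Chapter II and Appendix]{L}),
and $Rf_0$ is a multiple of its gradient.
By \eqref{equilibrium}, the middle term of \eqref{main} and the right-hand side of \eqref{level} vanish for $f_0$. This proves (a).

For $M\geq2$ put $f_M=\min\{f_0,M\}$ and $g_M=f_0-f_M$. The distribution function of $f_0$ gives
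\begin{equation*}
\|f_M\|_2^2\geq c\log M,\qquad\|f_M\|_4\leq CM^{1/2},\qquad\|g_M\|_r\leq CM^{1-2/r}\quad(1<r<2).
\end{equation*}
By \eqref{equilibrium}, $Rf_M=-Rg_M$ a.e. in $B$. Hence
\begin{equation*}
\|Rf_M\|_{L^r(B)}\leq CM^{1-2/r}\qquad(1<r<2).
\end{equation*}
If $1<q<2$, then as $M\to\infty$ we have $\|f_M\|_q\to\|f_0\|_q>0$, while
\begin{equation*}
\int f_M|Rf_M|^{q-1}dx\leq\|f_0\|_q\,\|Rf_M\|_{L^q(B)}^{q-1}\longrightarrow0 .
\end{equation*}
If $q=2$, then $\|f_M\|_2\to\infty$, while
\begin{equation*}
\int_B\big(f_M+|Rf_M|\big)|Rf_M|\,dx\leq C\,\|f_M\|_4\,\|Rf_M\|_{L^{4/3}(B)}\leq CM^{1/2}M^{-1/2}=C .
\end{equation*}
This proves (b) and, by \eqref{conjugate}, also (c).
\end{proof}

\begin{remark}
In the Signorini problem with obstacle $\psi$, the function $f=-\partial_yU(\cdot,0)$ is the contact pressure,
and $\nabla_xU(\cdot,0)=\nabla\psi$ a.e. on the contact set $\Sigma$.
For a solution in the class \eqref{mixed} with $0<|\Sigma|<\infty$, Theorem \ref{th:mixed} and H\"older's inequality give
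\begin{equation*}
\frac{1}{|\Sigma|}\int_\Sigma f\,dx\leq C_q'\left(\frac{1}{|\Sigma|}\int_\Sigma|\nabla\psi|^qdx\right)^{1/q},\qquad 2<q<\infty .
\end{equation*}
Thus the mean pressure is controlled by the slope of the obstacle on the contact set alone, however fragmented that set may be.
\end{remark}

\end{document}
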